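\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Convergence of the genus expansion in Chern--Simons theory}
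\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the configuration space integrals of a closed manifold grow at most exponentially with the size of the graph. We deduce 't Hooft's convergence conjecture for Chern--Simons theory on any closed oriented 3-manifold, expanded around any flat connection: the terms of the genus expansion converge in a common domain and grow at most like $C^g(2g)!$. Zero modes and Wilson loops of arbitrary color are allowed.

We also show that in every dimension the effective action of an AKSZ theory with analytic interaction converges in the zero modes at each loop order, and is Gevrey-1 in the loop order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented 3-manifold and let $\cV$ be a flat complex vector bundle on $M$. Perturbative Chern--Simons theory attaches to this pair the free energy
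\[
F=\sum_\Gamma \frac{\hbar^{\ell(\Gamma)-1}}{|\Aut\Gamma|}\int_{\Conf_{V\Gamma}(M)}\omega_\Gamma .
\]
Here $\Gamma$ runs over connected trivalent graphs, $\ell(\Gamma)$ is the loop order, and $\omega_\Gamma$ is a product of propagators, one for each edge. For acyclic connections such integrals go back to Axelrod and Singer \cite{AS} and Kontsevich \cite{Ko}, see also \cite{BC}. In general the graphs acquire legs, and $F$ is a formal function of the \emph{zero modes} $a\in H^\bullet(M;\End\cV)$. This was worked out by Cattaneo and Mnev \cite{CM} for the trivial connection; we refer to Mnev and Wernli \cite{MW} for general flat connections.

The number of graphs grows factorially, and $F$ is expected to diverge. Following 't Hooft \cite{tH1}, one lets the rank vary. One fixes flat bundles $\cV_1,\dots,\cV_r$, takes $\cV=\bigoplus_i\cV_i\otimes\C^{N_i}$, and sets $t_i=\hbar N_i$. The sum then reorganizes itself according to the genus of ribbon graphs,
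\[
F=\sum_{g\geq 0}\hbar^{2g-2}F_g(t_1,\dots,t_r).
\]
\emph{'t Hooft's conjecture} asserts that the series $F_g$ converge in a neighborhood of the origin that does not depend on $g$. We take this formulation from \cite[Conjecture 1.1]{GLM}, where it is pointed out that it makes sense for any gauge theory; see also \cite{KNN,tH2}. It is what allows one to regard the $F_g$ as functions, and so to compare them with the amplitudes of a string theory.

For general 3-manifolds, the results we know of concern the trivial connection, and replace the Feynman integrals by the combinatorially defined LMO invariant. Garoufalidis and L\^e \cite{GL} showed that this invariant gives Gevrey-1 series, and Garoufalidis, L\^e and Mari\~no \cite{GLM} proved 't Hooft's conjecture for it. Their proofs use a surgery presentation and the Kontsevich integral. They do not apply to other flat connections, and they do not see the dependence on the zero modes: the LMO invariant is trivial when $b_1(M)>3$. Non-trivial backgrounds have been studied on lens spaces and Seifert manifolds, where there are exact matrix models \cite{Ma1,AKMV}.

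In this paper we prove the conjecture for the Feynman integrals themselves, for every $M$ and all flat bundles $\cV_i$. The bundles need not be unitary, irreducible or rigid.

It is well understood that one needs a bound on each integral that is exponential in the size of the graph \cite{GLM,Ma2}. The difficulty is the singularity of the propagator. Convergence of a single integral is proved by extending $\omega_\Gamma$ to the Fulton--MacPherson--Axelrod--Singer compactification. The number of strata of this space grows factorially with the number of points, and the argument gives no uniform constant. Our first result is the uniform bound, on closed manifolds of any dimension. We obtain it by comparing the integral with the number of isolated solutions of a system of polynomial equations. The degree of the system is fixed, and the number of unknowns is linear in the size of the graph.

\subsection*{Overview and main results}

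Let $M$ be a closed smooth manifold of dimension $D\geq1$, and let $K\subset M$ be a closed submanifold of positive dimension, or empty. Let $\FM_M(2)$ be the real oriented blow-up of the diagonal in $M\times M$. We fix Riemannian metrics on the compact manifolds $M$ and $\FM_M(2)$, and write $\|\cdot\|$ for the supremum norm of a differential form.

\begin{thm}\label{thm:bound}
There is a constant $C$ with the following property. Let $\Gamma$ be a directed graph without tadpoles, with sets $V\Gamma$, $E\Gamma$, $L\Gamma$ of vertices, edges and legs. Choose $Y_v\in\{M,K\}$ for each vertex $v$, a bounded form $\phi_e$ on $\FM_M(2)$ for each edge $e$, and a bounded form $\alpha_l$ on $M$ for each leg $l$. Then
\[
\int\Big|\bigwedge_{e}\pi_e^*\phi_e\wedge\bigwedge_l\pi_l^*\alpha_l\Big|
\leq C^{|V\Gamma|+|E\Gamma|+|L\Gamma|}\prod_e\|\phi_e\|\prod_l\|\alpha_l\| .
\]
The integral is over configurations of distinct points $x_v\in Y_v$. The maps $\pi_e$ and $\pi_l$ record the positions of the ends of $e$ and of the vertex of $l$.
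\end{thm}

Now let $M$ again be an oriented 3-manifold, and let $K$ be a link. Let $\bc=(c_1,\dots,c_p)$ be a tuple of loops, where $c_j$ runs $w_j\geq 1$ times around a component of $K$, in either direction. Put $|\bc|=\sum_jw_j$. The connected correlator of the Wilson loops along the $c_j$ has an expansion
\[
F(\bc)=\sum_{g\geq0}\hbar^{2g-2+p}F_g(\bc),
\]
and $p=0$ gives the free energy. A zero mode is a tuple of matrices $X_\mu$, and $F_g(\bc)$ is a power series in the $t_i$ and in the variables $\tau(\xi)=\hbar\tr\xi$, where $\xi$ is a non-empty word in the $X_\mu$. Its coefficients do not depend on the $N_i$. The definitions are recalled in Section \ref{sec:genus}. We denote by $F_{g,h,k}(\bc)$ the part of degree $h$ in the variables $t_i,\tau(\xi)$ and of total word length $k$.

\begin{thm}\label{thm:genus}
There is a constant $C$, independent of $g,h,k$ and $\bc$, such that
\[
\|F_{g,h,k}(\bc)\|_1\leq C^{g+h+k+|\bc|}\,p!\,(2g)! ,
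\]
where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients.
\end{thm}

\begin{cor}['t Hooft's conjecture]\label{cor:thooft}
Let $\epsilon=1/(2C)$. All the series $F_g(\bc)$ converge absolutely for $|t_i|\leq\epsilon$ and $|\tau(\xi)|\leq\epsilon^{1+\mathrm{length}(\xi)}$, and there
\[
|F_g(\bc)|\leq 4\,C^{g+|\bc|}\,p!\,(2g)! .
\]
In particular this holds if $|\hbar|\sum_iN_i\leq\epsilon$ and the zero mode lies in $H^1(M;\End\cV)$, with all $X_\mu$ of operator norm at most $\epsilon$.
\end{cor}

The number of tuples $\bc$ of given size $|\bc|$ is at most exponential in $|\bc|$. Hence in each genus the exponential generating function of all correlators, as considered by Ooguri and Vafa \cite{OV}, also converges in a domain independent of $g$.

Our next result concerns a fixed gauge group, and more generally topological field theories of AKSZ type \cite{AKSZ} in any dimension. Let $W_{\ell,k}$ be the part of the effective action of loop order $\ell$ and of degree $k$ in the zero modes, see Definition \ref{def:W}.

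\begin{thm}\label{thm:action}
For every closed oriented manifold and every theory with analytic interaction there is a constant $C$ such that
\[
\|W_{\ell,k}\|_1\leq C^{\ell+k}\,\ell! .
\]
In particular, the series $W_\ell=\sum_kW_{\ell,k}$ converge in a common neighborhood of the origin, and the Borel transform $\sum_\ell W_\ell(a)\zeta^\ell/\ell!$ is holomorphic near $(a,\zeta)=(0,0)$.
\end{thm}

This covers the reducible connections, whose Borel transforms are central in the study of resurgence in Chern--Simons theory \cite{GMP}. Since the estimate is uniform in the zero modes, one can also integrate them out.

\begin{cor}[Theorem \ref{thm:degenerate} below]
The stationary phase expansion of Chern--Simons theory at a degenerate isolated irreducible flat connection is a finite sum of terms $\hbar^{\beta}(\log\hbar)^jZ_{\beta,j}(\hbar)$, where $\beta\in\Q$ and each $Z_{\beta,j}$ is a Gevrey-1 series.
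\end{cor}

\begin{rem}
The estimates hold for every bounded propagator. They therefore do not depend on the results of \cite{AS,BC,CM,MW} describing how the Feynman sums change with the propagator. Our statements are about these sums. We leave out the classical action, the Gaussian prefactor, and the framing counterterms that are used when the propagator is not adapted to a framing. We make no claim about Borel summability, about integration over positive-dimensional families of flat connections, or about the comparison with the LMO invariant.
\end{rem}

\subsection*{Plan of the paper}
In Section \ref{sec:coordinates} we put algebraic coordinates on $\FM_M(2)$, and in Section \ref{sec:bound} we use them to prove Theorem \ref{thm:bound}. Section \ref{sec:count} contains a count of ribbon graphs that is uniform in the genus. Theorems \ref{thm:action} and \ref{thm:genus} are proved in Sections \ref{sec:action} and \ref{sec:genus}, and degenerate connections are treated in Section \ref{sec:degenerate}. The example in Appendix \ref{app:circle} shows that the radius of convergence in Theorem \ref{thm:action} can be finite.

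\subsection*{Notations and conventions}
A \emph{graph} is a finite non-empty set of half-edges, with a partition into vertices and an involution $\iota$. The 2-cycles of $\iota$ are the edges, and its fixed points are the legs. A tadpole is an edge with both halves at the same vertex. Automorphisms are permutations of the half-edges; they may permute the legs. The loop order of a connected graph is $|E\Gamma|-|V\Gamma|+1$.

Forms have complex coefficients and need not be homogeneous. Under an integral sign, $|\omega|$ is the density defined by the top degree part of $\omega$. Gradings are by $\Z$ or $\Z/2$. We write $\pm$ for Koszul and orientation signs. They play no role, because every term is estimated by its absolute value. A series $\sum_n z_n\hbar^n$ is \emph{Gevrey-1} if $|z_n|\leq C^{n+1}n!$ for some $C$.

\section{Algebraic coordinates on the blow-up}\label{sec:coordinates}

\subsection{Real algebraic sets}
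We use two classical theorems. The first is due to Nash and Tognoli \cite{To} when $K$ is empty, and to Akbulut and King \cite{AK} in general.

\begin{thm}\label{thm:nash}
Let $M$ be a closed smooth manifold and $K\subset M$ a closed smooth submanifold. There is a smooth embedding of $M$ in some $\R^\nu$ under which the images of $M$ and $K$ are real algebraic sets.
\end{thm}

\begin{thm}[Milnor \cite{Mi}]\label{thm:milnor}
Let $Z\subset\R^n$ be the common zero set of finitely many polynomials of degree at most $\delta$. The sum of the Betti numbers of $Z$ is at most $\delta(2\delta-1)^{n-1}$. In particular, $Z$ has at most $(2\delta)^n$ isolated points.
\end{thm}

\begin{convention}
We fix an embedding $M\subset\R^\nu$ as in Theorem \ref{thm:nash}, rescaled so that $M$ lies in the ball of radius $1/2$ about the origin. We fix $\delta\geq 3$ such that $M$ and $K$ are defined by polynomials of degree at most $\delta$.
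\end{convention}

\subsection{Bounded forms}
The space $\FM_M(2)$ is a compact manifold with boundary, whose interior is $\Conf_2(M)$. A local parametrization $\psi$ of $M$ gives coordinates $(z,s,\theta)\in\R^D\times[0,\infty)\times S^{D-1}$ near the boundary. In these coordinates the projection to $M\times M$ is $(\psi(z),\psi(z+s\theta))$.

A form on $M$ or on $\FM_M(2)$ is \emph{bounded} if it is Borel measurable and has finite supremum norm. Smooth forms are bounded. By compactness, a change of metric changes all norms by at most a fixed factor.

For $(x,y)\in\Conf_2(M)$ put $\rho=|y-x|$ and $u=(y-x)/\rho$, using the Euclidean norm of $\R^\nu$.

\begin{lemma}\label{lem:immersion}
The map $J=(x,\rho,u)$ extends to a smooth immersion $\FM_M(2)\to\R^{2\nu+1}$ with image in $[-1,1]^{2\nu+1}$.
\end{lemma}

\begin{proof}
On the interior $J$ is an immersion, since $y=x+\rho u$. Near the boundary we have $y-x=s\,q(z,s,\theta)$, where
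\[
q(z,s,\theta)=\int_0^1d\psi_{z+\lambda s\theta}(\theta)\,d\lambda
\]
is smooth and nowhere zero. Hence $\rho=s|q|$ and $u=q/|q|$ are smooth up to $s=0$. Let $(\dot z,\dot s,\dot\theta)$ be in the kernel of $dJ$ at a point with $s=0$. The component $x$ gives $\dot z=0$, and the component $\rho$ gives $\dot s=0$. The component $u$ then shows that $d\psi_z(\dot\theta)$ is proportional to $d\psi_z(\theta)$. Since $\dot\theta\perp\theta$, this forces $\dot\theta=0$. The bound on the image follows from our normalization of $M$.
\end{proof}

\begin{lemma}\label{lem:expand}
Give $M$ and $\FM_M(2)$ the metrics induced by the inclusion in $\R^\nu$ and by $J$. Bounded forms $\alpha$ on $M$ and $\phi$ on $\FM_M(2)$ can be written as
\[
\alpha=\sum_{I\subset\{1,\dots,\nu\}}f'_I\,dx_I,\qquad
\phi=\sum_{I\subset\{1,\dots,2\nu+1\}}f_I\,dJ_I,
\]
with Borel functions satisfying $|f'_I|\leq\|\alpha\|$ and $|f_I|\leq\|\phi\|$. Here $dJ_I$ is the product of the differentials of the components of $J$ indexed by $I$, and likewise for $dx_I$.
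\end{lemma}

\begin{proof}
The map $dJ$ identifies each tangent space isometrically with a subspace of $\R^{2\nu+1}$. Pull back the value of $\phi$ along the orthogonal projection onto this subspace. This gives an alternating form on $\R^{2\nu+1}$ of the same norm. Let the $f_I$ be its coefficients in the standard orthonormal basis. They are Borel because the projection depends continuously on the point. The argument for $\alpha$ is the same.
\end{proof}

\section{The exponential bound}\label{sec:bound}

\subsection{Proof of Theorem \ref{thm:bound}}
We may use the metrics of Lemma \ref{lem:expand}, since a change of metrics costs a fixed factor for each edge and each leg. Write $V,E,L$ for the numbers of vertices, edges and legs, and $e_-,e_+$ for the two ends of an edge $e$. We integrate over the larger open set
\[
U=\Big\{(x_v)\in\prod_vY_v\ \Big|\ x_{e_-}\neq x_{e_+}\text{ for all }e\Big\},
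\]
which is a manifold of dimension $m\leq\nu V$. Let $\rho_e$ and $u_e$ be the pullbacks of $\rho$ and $u$ under $\pi_e$. We call a function on $U$ \emph{basic} if it is one of the $\rho_e$, or a component of one of the $x_v$ or $u_e$. Basic functions take values in $[-1,1]$.

\begin{lemma}\label{lem:basic}
For basic functions $G_1,\dots,G_m$ we have
\[
\int_U|dG_1\wedge\dots\wedge dG_m|\leq 2^m(2\delta)^{\nu V+(\nu+2)E}.
\]
\end{lemma}

\begin{proof}
Let $G=(G_1,\dots,G_m)$, and let $U'\subset U$ be the open set on which $G$ is a local diffeomorphism. The integrand vanishes outside $U'$. By the change of variables formula the integral equals
\[
\int_{[-1,1]^m}\#\big(U'\cap G^{-1}(y)\big)\,dy .
\]
The points of $U'\cap G^{-1}(y)$ are isolated in $G^{-1}(y)$. It thus suffices to show that each fiber $G^{-1}(y)$ has at most $(2\delta)^{\nu V+(\nu+2)E}$ isolated points.

Regard $x_v\in\R^\nu$, $u_e\in\R^\nu$ and $\rho_e\in\R$ as independent unknowns, and add an unknown $z_e\in\R$ for each edge. Let $Z\subset\R^{\nu V+(\nu+2)E}$ be defined by
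\[
x_v\in Y_v,\qquad x_{e_+}-x_{e_-}=\rho_eu_e,\qquad |u_e|^2=1,\qquad \rho_ez_e^2=1,\qquad G_i=y_i ,
\]
for all $v$, $e$ and $i$. Each $G_i$ is now one of the unknowns, so these are polynomial equations of degree at most $\delta$. On $Z$ we have $\rho_e>0$. Hence $(x_v)\in U$, and $\rho_e$ and $u_e$ have their previous meaning. The projection to the $x_v$ is therefore a continuous surjection $Z\to G^{-1}(y)$, whose fibers consist of $2^E$ points. Every point above an isolated point of $G^{-1}(y)$ is isolated in $Z$. We conclude by Theorem \ref{thm:milnor}.
\end{proof}

Now expand all the $\phi_e$ and $\alpha_l$ by Lemma \ref{lem:expand}. The top degree part of the integrand becomes a sum of at most $2^{(2\nu+1)E+\nu L}$ terms
\[
f\,dG_1\wedge\dots\wedge dG_m,\qquad |f|\leq\prod_e\|\phi_e\|\prod_l\|\alpha_l\|,
\]
with basic functions $G_i$. We apply Lemma \ref{lem:basic} to each term. Since
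\[
2^{(2\nu+1)E+\nu L}\;2^{\nu V}\,(2\delta)^{\nu V+(\nu+2)E}\leq(8\delta)^{(\nu+2)(V+E+L)},
\]
the theorem holds with $C=(8\delta)^{\nu+2}$. \qed

\subsection{Coefficients in a vector bundle}\label{sec:bundle}
Let $\cE$ be a graded hermitian vector bundle of finite rank on $M$. Fix the following bounded forms:
\begin{itemize}
\item a form $\phi$ on $\FM_M(2)$ with values in $\cE\boxtimes\cE$, the \emph{propagator};
\item a form $\eta$ on $M$ with values in $\cE\otimes\cE$, the value of a tadpole (it may be zero);
\item forms $\alpha_1,\dots,\alpha_b$ on $M$ with values in $\cE$.
\end{itemize}
Let $\Gamma$ be a graph, possibly with tadpoles, whose legs are labeled by indices $\mu(l)\in\{1,\dots,b\}$. Direct the edges and choose $Y_v\in\{M,K\}$ as before. Place $\eta$ on the tadpoles, $\phi$ on the other edges and $\alpha_{\mu(l)}$ on the leg $l$. The product $\Omega_{\Gamma,\mu}$ of these forms takes values in a tensor product of fibers of $\cE$, with one factor for each half-edge.

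A \emph{contraction of size at most $S$} is a linear form $T$ on this tensor product, depending measurably on the configuration, whose values on products of unit vectors have modulus at most $S$.

\begin{prop}\label{prop:bundle}
There is a constant $C_1\geq 1$ such that
\[
\int|T(\Omega_{\Gamma,\mu})|\leq S\,C_1^{\,n}
\]
for every graph with $n$ half-edges, all $\mu$ and $Y_v$, and every contraction $T$ of size at most $S$.
\end{prop}

\begin{proof}
Partition $M$ into finitely many Borel sets over which $\cE$ is trivial. This gives a homogeneous Borel orthonormal frame of $\cE$ on all of $M$. Split $\phi$, $\eta$ and the $\alpha_\mu$ into their components with respect to this frame and to the form degree. We obtain a finite list of bounded scalar forms. Say that there are at most $P$ of them and that their norms are at most $P$, where $P\geq1$.

The form $\Omega_{\Gamma,\mu}$ has at most $n$ factors. Hence $T(\Omega_{\Gamma,\mu})$ is a sum of at most $P^n$ products of forms from the list, each multiplied by a Borel function of modulus at most $S$. We regard the factors coming from tadpoles as legs and apply Theorem \ref{thm:bound}, with a constant $C\geq1$. There are at most $n$ vertices, so each term contributes at most $SC^{2n}P^n$. We can take $C_1=C^2P^2$.
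\end{proof}

\subsection{Historic remark}
Campos and Willwacher \cite{CW} used the Nash--Tognoli theorem, together with the direction vectors in the ambient $\R^\nu$ (cf.\ \cite{Si}), to make the configuration space integrals of a closed manifold semi-algebraic. The set-up of Section \ref{sec:coordinates} is a two-point version of theirs. Estimating integrals on semi-algebraic sets by counting points in fibers is a classical technique, see \cite{YC}. For Kontsevich's weights in the upper half-plane, an interpretation by degrees of maps is given in \cite{Po}, and an exponential bound for the graphs of linear Poisson structures in \cite{ADS}.

\section{Counting ribbon graphs}\label{sec:count}

A \emph{ribbon graph} is a graph with a cyclic order at each vertex. Equivalently, it is a set of half-edges with an involution $\iota$ and a permutation $\sigma$ whose cycles are the vertices. The \emph{faces} are the cycles of $\sigma\iota$. The genus $g$ of a connected ribbon graph $R$ with $h$ faces is given by
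\[
|VR|-|ER|+h=2-2g .
\]

An estimate of the following type is derived in \cite{GLM} from the asymptotic enumeration of maps. We need legs, arbitrary valences and uniformity in $g$, so we give a direct proof. It is based on the tree-cotree decomposition, see \cite{Ep}.

\begin{prop}\label{prop:count}
There are at most $9^n(2g)!$ isomorphism classes of connected ribbon graphs of genus $g$ with $n$ half-edges.
\end{prop}

Recall that multiplying a permutation by a transposition $(\kappa\,\kappa')$ merges two cycles if $\kappa$ and $\kappa'$ lie in different cycles, and splits one cycle into two arcs otherwise.

\begin{lemma}\label{lem:noncrossing}
Let $\gamma$ be an $n$-cycle, and let $\theta_1,\dots,\theta_s$ be disjoint transpositions such that $\gamma\theta_1\cdots\theta_s$ has $s+1$ cycles. Then no two of the pairs $\theta_i$ cross in the cyclic order $\gamma$.
\end{lemma}

\begin{proof}
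If $\theta_i$ and $\theta_j$ cross, then $\gamma\theta_i\theta_j$ is a single cycle. The transpositions commute, and each of the others adds at most one cycle. The product would then have at most $s-1$ cycles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
To \emph{cut} an edge is to turn its halves into legs. This multiplies $\sigma\iota$ by the corresponding transposition.

If $R$ has several faces, some edge has its halves in different faces. Indeed, otherwise each face would be stable under $\iota$ and $\sigma$, contradicting connectedness. Cutting such an edge merges the two faces, so the graph stays connected and keeps its genus. After $h-1$ cuts we reach a ribbon graph $(\sigma,\iota_1)$ with one face, and hence with $|VR|-1+2g$ edges. Choose a spanning tree in it and cut the remaining $2g$ edges. The result $(\sigma,\iota_2)$ is a tree with legs, which again has one face.

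We apply Lemma \ref{lem:noncrossing} twice. The edges of the tree do not cross in the cyclic order $\sigma\iota_2$, because $(\sigma\iota_2)\iota_2=\sigma$ has $|VR|$ cycles. The $h-1$ edges that were cut first do not cross in the cyclic order $\sigma\iota_1$, because $\sigma\iota$ has $h$ cycles. Fix a half-edge, so that both cyclic orders become linear orders. A non-crossing family of pairs is determined by the set of first elements and the set of second elements of its pairs.

List the half-edges in the order $\sigma\iota_2$, and record for each one which of six types it has:
\begin{itemize}
\item first or second half of an edge of the tree, in the order $\sigma\iota_2$;
\item first or second half of one of the $h-1$ edges, in the order $\sigma\iota_1$;
\item half of one of the $2g$ edges;
\item leg of $R$.
\end{itemize}
Record also the matching of the $4g$ half-edges of the fifth type. These data determine $R$. The first two types give $\iota_2$, and hence $\sigma$. The matching gives $\iota_1$, and hence the order $\sigma\iota_1$. The third and fourth types then give $\iota$. The number of graphs is therefore at most
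\[
6^n(4g-1)!!=6^n\,4^{-g}\binom{4g}{2g}(2g)!\leq 6^n\,4^g\,(2g)! .
\]
Finally $4g\leq n$, so that $6^n4^g\leq(6\sqrt2)^n\leq 9^n$.
\end{proof}

\section{The effective action}\label{sec:action}

\subsection{Feynman rules}
Let $M$ be closed and oriented, of any dimension $D\geq 1$. A \emph{theory with analytic interaction} consists of data $\cE,\phi,\eta,\alpha_1,\dots,\alpha_b$ as in Section \ref{sec:bundle}, with the $\alpha_\mu$ homogeneous, and of continuous graded symmetric $j$-linear forms $\Theta_j$ on the fibers of $\cE$, for $j\geq3$. We require that for some $B\geq1$
\begin{equation}\label{eq:analytic}
|\Theta_j(e_1,\dots,e_j)|\leq B^j\,j!\qquad\text{for all unit vectors }e_1,\dots,e_j .
\end{equation}
By the Cauchy estimates, this holds if $\sum_j\Theta_j/j!$ is the fiberwise Taylor series of a bounded function on a neighborhood of the zero section that is holomorphic on the fibers. We write the zero mode as $a=\sum_\mu a^\mu\alpha_\mu$, with graded commuting coordinates $a^\mu$.

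\begin{defi}\label{def:W}
Let $\Gamma$ be a connected graph whose vertices have valence $|v|\geq 3$. Let $T_\Gamma$ be the contraction that applies $\Theta_{|v|}$ at each vertex $v$, and put
\[
W_\Gamma=\sum_{\mu}\pm\Big(\int_{\Conf_{V\Gamma}(M)}T_\Gamma(\Omega_{\Gamma,\mu})\Big)\prod_{l}a^{\mu(l)} .
\]
The \emph{effective action} is $W=\sum_{\ell,k}\hbar^\ell W_{\ell,k}$, where $W_{\ell,k}$ is the sum of $W_\Gamma/|\Aut\Gamma|$ over the isomorphism classes of such graphs of loop order $\ell$ with $k$ legs.
\end{defi}

\begin{rem}\label{rem:CS}
In Chern--Simons theory $D=3$, and $\cE$ is the complexified adjoint bundle of the flat connection, shifted in degree by one. The only interaction is $\Theta_3=\langle-,[-,-]\rangle$, and the $\alpha_\mu$ represent a basis of the twisted cohomology. The propagator is a smooth 2-form on $\FM_M(2)$ whose differential represents the diagonal class. It can be obtained from a global angular form, extended by a cutoff function and corrected by a smooth form on $M\times M$ \cite{BC,CM}. The Hodge propagator of \cite{AS} is also smooth on $\FM_M(2)$. We only use that $\phi$ is bounded.
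\end{rem}

\subsection{Proof of Theorem \ref{thm:action}}
Let $\Gamma$ have loop order $\ell$, $k$ legs and $n$ half-edges. We have $\sum_v(|v|-2)=2\ell-2+k$ and $|v|\leq3(|v|-2)$. Hence
\begin{equation}\label{eq:n}
n\leq 6\ell+3k .
\end{equation}
By \eqref{eq:analytic}, the contraction $T_\Gamma$ has size at most
\[
\prod_vB^{|v|}\,|v|!\leq(2B)^n\prod_v(|v|-1)! .
\]
There are at most $(b+1)^n$ labelings $\mu$. With $C_2=2B(b+1)C_1$, Proposition \ref{prop:bundle} gives
\[
\|W_\Gamma\|_1\leq C_2^{\,n}\prod_v(|v|-1)! .
\]
The product on the right is the number of ribbon structures on $\Gamma$. The group $\Aut\Gamma$ acts on these structures, and its orbits are the isomorphism classes of ribbon graphs $R$ with underlying graph $\Gamma$. Therefore
\begin{equation}\label{eq:orbits}
\frac{\prod_v(|v|-1)!}{|\Aut\Gamma|}=\sum_{R}\frac1{|\Aut R|} .
\end{equation}
Each such $R$ satisfies $\ell=2g+h-1\geq 2g$. By \eqref{eq:n} and Proposition \ref{prop:count},
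\[
\|W_{\ell,k}\|_1\leq\sum_{1\leq n\leq6\ell+3k}\ \sum_{2g\leq\ell}(9C_2)^n(2g)!
\leq(6\ell+3k)(\ell+1)(9C_2)^{6\ell+3k}\,\ell! .
\]
This is at most $C^{\ell+k}\ell!$ for a suitable $C$. The statements about convergence follow by summing geometric series. \qed

\section{The genus expansion}\label{sec:genus}

In this section $M$ is a closed oriented 3-manifold, $K$ is a link, and $\cV_1,\dots,\cV_r$ are flat complex vector bundles. We give them hermitian metrics, which need not be parallel.

\subsection{The data}
Put $\cE_{ij}=\Hom(\cV_j,\cV_i)$. The trace pairs $\cE_{ij}$ with $\cE_{ji}$. Choose bounded propagators $\phi_{ij}$ with values in $\cE_{ij}\boxtimes\cE_{ji}$, and bounded tadpole forms $\eta_{ij}$ with values in $\cE_{ij}\otimes\cE_{ji}$. Choose smooth forms $\alpha_1,\dots,\alpha_b$ representing a homogeneous basis of $\bigoplus_{i,j}H^\bullet(M;\cE_{ij})$, each with values in a single $\cE_{ij}$. We call $(i,j)$ the type of the index $\mu$ if $\alpha_\mu$ takes values in $\cE_{ij}$.

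For $\cV=\bigoplus_i\cV_i\otimes\C^{N_i}$ we have
\[
\End\cV=\bigoplus_{i,j}\cE_{ij}\otimes\Hom(\C^{N_j},\C^{N_i}).
\]
The de Rham complex of $\End\cV$ is thus a sum of copies of those of the $\cE_{ij}$, and as usual we make the same choices on every copy. In terms of matrix units $e_{xy}$, the propagator and the zero mode are
\begin{equation}\label{eq:largeN}
\phi=\sum_{i,j}\phi_{ij}\otimes\sum_{x\leq N_i,\,y\leq N_j}e_{xy}\otimes e_{yx},
\qquad a=\sum_\mu\alpha_\mu\otimes X_\mu ,
\end{equation}
and $\eta$ is defined in the same way as $\phi$. For $\mu$ of type $(i,j)$, the matrix $X_\mu$ has size $N_i\times N_j$. Its entries are graded commuting variables, which are even when $\alpha_\mu$ is a 1-form.

\subsection{Ribbon graphs and Wilson loops}
Let $\bc=(c_1,\dots,c_p)$ be as in the introduction. We identify each component of $K$ with $\R/\Z$, so that $c_j$ is parametrized by $\R/w_j\Z$. Consider connected ribbon graphs $R$ with $p$ numbered \emph{marked} vertices, of any positive valence, all of whose other vertices are trivalent. We call the latter \emph{ordinary}, and denote their number by $v(R)$. The weight $W_R$ is the integral defined by the following rules.
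\begin{itemize}
\item An ordinary vertex is a point of $M$. Its half-edges are contracted, in their cyclic order, with $\tr(A_1A_2A_3)$.
\item The $j$-th marked vertex, of valence $m$, is a cyclically ordered tuple of points $s_1,\dots,s_m\in\R/w_j\Z$, one for each half-edge. Its half-edges are contracted with
\[
\tr(A_1U_1A_2U_2\cdots A_mU_m),
\]
where $U_i$ is the parallel transport along $c_j$ from $s_{i+1}$ back to $s_i$.
\item The legs carry $a$, the tadpoles at ordinary vertices carry $\eta$, and all other edges carry $\phi$.
\end{itemize}
We discard the null set where two of the points have the same image in $M$. The connected correlator is
\[
F(\bc)=\sum_R\frac{\hbar^{|ER|-v(R)}}{|\Aut R|}\,W_R .
\]
The second rule is the expansion of the trace of the holonomy into iterated integrals; its constant term is omitted. For $p=0$ we have $F=\hbar^{-1}W$, with $W$ as in Remark \ref{rem:CS}. Indeed, the two terms of $\tr(A_1[A_2,A_3])$ correspond to the two cyclic orders at a vertex, and the symmetry factors agree as in \eqref{eq:orbits}.

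\subsection{Dependence on the ranks}
We recall 't Hooft's computation \cite{tH1}. A \emph{labeling} $\lambda$ of $R$ assigns a color $i(\kappa)\in\{1,\dots,r\}$ to each half-edge $\kappa$, and an index $\mu(\kappa)$ to each leg. We require that $i(\sigma\iota\kappa)=i(\kappa)$ if $\kappa$ is not a leg, and that $\mu(\kappa)$ has type $(i(\kappa),i(\sigma\kappa))$ if it is.

Let $I(R,\lambda)\in\C$ be the integral given by the rules above for $N_1=\dots=N_r=1$, with the following changes. The edge containing $\kappa$ carries only the block of $\phi$ or $\eta$ with indices $(i(\kappa),i(\sigma\kappa))$, and a leg $\kappa$ carries $\alpha_{\mu(\kappa)}$.

A face $f$ without legs has a constant color $i$, and we put $\tau_f=t_i=\hbar N_i$. If $f$ contains legs $\kappa_1,\dots,\kappa_s$, in this cyclic order, we put $\tau_f=\tau(\xi)=\hbar\tr\xi$ with $\xi=X_{\mu(\kappa_1)}\cdots X_{\mu(\kappa_s)}$.

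\begin{lemma}\label{lem:faces}
If $R$ has genus $g$, then
\[
\hbar^{|ER|-v(R)}\,W_R=\hbar^{2g-2+p}\sum_\lambda\pm I(R,\lambda)\prod_f\tau_f .
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:largeN}. The parallel transports act trivially on the factors $\C^{N_i}$. After fixing the blocks and the indices of the legs, the weight is therefore the product of $I(R,\lambda)$ and a contraction of matrix units. Let $(x_\kappa,y_\kappa)$ be the matrix indices at the half-edge $\kappa$. The traces at the vertices impose $y_\kappa=x_{\sigma\kappa}$. If $\kappa$ is not a leg, its edge imposes $y_{\iota\kappa}=x_\kappa$, so that $x_{\sigma\iota\kappa}=x_\kappa$. If $\kappa$ is a leg, it contributes the entry of $X_{\mu(\kappa)}$ in position $(x_\kappa,x_{\sigma\iota\kappa})$. Summing over the indices along a face $f$ gives $\hbar^{-1}\tau_f$. Finally, Euler's formula reads $|ER|-v(R)=2g-2+p+h$.
\end{proof}

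We now regard the $t_i$ and the $\tau(\xi)$ as free graded commuting variables, where words are taken up to cyclic rotation, with the Koszul sign. By Lemma \ref{lem:faces} we have $F(\bc)=\sum_g\hbar^{2g-2+p}F_g(\bc)$, where $F_g(\bc)=\sum_{h,k}F_{g,h,k}(\bc)$ and
\begin{equation}\label{eq:Fghk}
F_{g,h,k}(\bc)=\sum_R\frac1{|\Aut R|}\sum_\lambda\pm I(R,\lambda)\prod_f\tau_f .
\end{equation}
Here $R$ runs over the graphs of genus $g$ with $h$ faces and $k$ legs.

\subsection{Proof of Theorem \ref{thm:genus}}

\begin{lemma}\label{lem:I}
There is a constant $C_3\geq1$ such that $|I(R,\lambda)|\leq C_3^{\,n+|\bc|}$ for all $\bc$, all $R$ with $n$ half-edges and all $\lambda$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop:bundle} to the fixed bundle $\cE=\bigoplus_{i,j}\cE_{ij}$, with the Hilbert--Schmidt metric. Let $\Gamma$ be the graph obtained from $R$ by splitting each marked vertex into univalent vertices. Put $Y_v=K$ for these vertices and $Y_v=M$ for the ordinary ones. Then $I(R,\lambda)=\int T(\Omega_{\Gamma,\mu})$ for a contraction $T$ that first projects to the blocks prescribed by $\lambda$, and then has one factor for each vertex of $R$. The projections do not increase norms. Let $\varrho=\sum_i\rk\cV_i$. The factor of an ordinary vertex has size at most $\varrho$.

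Consider a marked vertex of valence $m$ whose loop has winding number $w$. Its factor vanishes unless the $m$ points lie on the relevant component $\R/\Z$ of $K$. In that case it is the sum of $\pm\tr(A_1U_1\cdots A_mU_m)$ over the cyclically ordered lifts $s_1,\dots,s_m\in[0,w)$ of the points. A lift is determined by the integer parts of the $s_i$, and these form a cyclic rotation of a non-decreasing sequence in $\{0,\dots,w-1\}$. Hence the number of lifts is at most
\[
m\binom{m+w-1}{m}\leq4^{m+w}.
\]
Let $u_0\geq1$ bound the operator norm of the parallel transport of $\bigoplus_i\cV_i$ along arcs of $K$ of length at most one, in either direction. The $m$ arcs defining the $U_i$ have total length $w$, so the product of the norms of the $U_i$ is at most $u_0^{m+w}$. The factor of the marked vertex thus has size at most $\varrho\,(4u_0)^{m+w}$.

Altogether $T$ has size at most $(4\varrho u_0)^{n+|\bc|}$, and we can take $C_3=4\varrho u_0C_1$.
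\end{proof}

Let $R$ occur in \eqref{eq:Fghk}. Let $n$ be its number of half-edges, and $m$ the total valence of its marked vertices. We have
\[
n=3v(R)+m=2|ER|+k,\qquad |ER|=v(R)+2g-2+p+h .
\]
It follows that $v(R)+m=4g+2h+2p+k-4$. Since $p\leq|\bc|$, we obtain
\[
n\leq 3\big(v(R)+m\big)\leq 12s,\qquad\text{where } s=g+h+k+|\bc| .
\]
For given $n$, there are at most $9^n(2g)!$ underlying ribbon graphs, by Proposition \ref{prop:count}. The marked vertices can be chosen in at most $n^p\leq e^np!$ ways, and there are at most $(r(b+1))^n$ labelings. With $C_4=9e\,r(b+1)C_3$, Lemma \ref{lem:I} gives
\[
\|F_{g,h,k}(\bc)\|_1\leq p!\,(2g)!\,C_3^{|\bc|}\sum_{n=1}^{12s}C_4^{\,n}\leq (2C_4)^{13s}\,p!\,(2g)! .
\]
This proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor:thooft}]
In the given domain each monomial of $F_{g,h,k}(\bc)$ has modulus at most $\epsilon^{h+k}$, and $\sum_{h,k\geq0}(C\epsilon)^{h+k}=4$. For the last statement, note that $|t_i|\leq\epsilon$ and
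\[
|\tau(\xi)|\leq|\hbar|\Big(\sum_iN_i\Big)\epsilon^{\mathrm{length}(\xi)}\leq\epsilon^{1+\mathrm{length}(\xi)} .\qedhere
\]
\end{proof}

\section{Degenerate flat connections}\label{sec:degenerate}

We return to a fixed gauge group, as in Remark \ref{rem:CS}, and consider a flat connection that is irreducible, in the sense that the adjoint cohomology $H^0$ vanishes. Its contribution to the path integral is obtained by integrating $e^{W/\hbar}$ over the zero modes in $H^1\cong\C^d$. We assume that $d\geq1$, and restrict all the $W_\ell$ to $H^1$. By Theorem \ref{thm:action} they are holomorphic near a closed ball $\mathbb B\subset\C^d$ about the origin, and
\begin{equation}\label{eq:sup}
\sup_{\mathbb B}|W_\ell|\leq2\,C^\ell\,\ell! .
\end{equation}
The function $f=-W_0$ vanishes to order at least three. We call the connection \emph{isolated} if $0$ is an isolated critical point of $f$, and we assume this from now on.

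\subsection{The amplitude}
Write $e^{W/\hbar}=e^{-f/\hbar}\sum_{s\geq0}A_s\hbar^s$.

\begin{lemma}\label{lem:amplitude}
There is a constant $C_5$ with $\sup_{\mathbb B}|A_s|\leq C_5^{s+1}s!$ for all $s$.
\end{lemma}

\begin{proof}
The series $\sum_s A_s\hbar^s$ equals $e^{W_1}e^{y}$, where $y=\sum_{s\geq1}W_{s+1}\hbar^s$. By \eqref{eq:sup} there is a constant $c$ with $\sup_{\mathbb B}|W_{s+1}|\leq c^ss!$ for $s\geq1$. For $s\geq 1$, the coefficient of $\hbar^s$ in $e^y$ is a sum over the $2^{s-1}$ compositions $s=s_1+\dots+s_j$. Each term is bounded by $c^ss_1!\cdots s_j!\leq c^ss!$.
\end{proof}

\subsection{Vanishing cycles}
Shrink $\mathbb B$ to a Milnor ball, so that $f|_{\mathbb B}$ is a locally trivial fibration over a punctured disk $0<|t|<t_0$. Let $\gamma(t)$ be a flat multivalued family of classes in the reduced homology $\tilde H_{d-1}(\mathbb B\cap f^{-1}(t))$. For a function $A$ holomorphic near $\mathbb B$, put
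\[
P_A(t)=\int_{\gamma(t)}\frac{A\,da^1\wedge\dots\wedge da^d}{df}.
\]

\begin{thm}[Malgrange \cite{Mal}, see {\cite[Chapter 10]{AGV}}]\label{thm:malgrange}
There is a finite set $\Sigma\subset\Q\cap(0,1]$, depending only on $f$, such that for every $A$
\[
P_A(t)=\sum_{\beta\in\Sigma}\sum_{q=0}^{d-1}t^{\beta-1}(\log t)^q\,h^A_{\beta,q}(t),
\]
with functions $h^A_{\beta,q}(t)=\sum_{m\geq0}h^A_{\beta,q,m}t^m$ that are holomorphic for $|t|<t_0$.
\end{thm}

\begin{lemma}\label{lem:periods}
Fix $0<t_1<t_0$. There is a constant $C_6$ such that $|h^A_{\beta,q,m}|\leq C_6\,t_1^{-m}\sup_{\mathbb B}|A|$ for all $A,\beta,q,m$.
\end{lemma}

\begin{proof}
Let $n=d\,|\Sigma|$. On the compact subset $\{|t|=t_1,\ 0\leq\arg t\leq2\pi n\}$ of the universal cover of the punctured disk, the classes $\gamma(t)$ are represented by finitely many compact smooth families of cycles, on which $df$ does not vanish. Hence $|P_A(t)|\leq c\sup_{\mathbb B}|A|$ on this set, with $c$ independent of $A$.

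Take $|t|=t_1$ and $0\leq\arg t\leq2\pi$. The $n$ values $P_A(e^{2\pi ij}t)$, for $0\leq j<n$, are obtained from the $n$ values $h^A_{\beta,q}(t)$ by applying the matrix with entries
\[
e^{2\pi ij\beta}\,t^{\beta-1}(\log t+2\pi ij)^q .
\]
The numbers $e^{2\pi i\beta}$ are distinct. As sequences in $j$, these entries therefore form a basis of the solutions of the linear recurrence with characteristic polynomial $\prod_\beta(z-e^{2\pi i\beta})^d$. A solution is determined by its first $n$ terms, so the matrix is invertible. Its inverse is continuous in $t$, and hence bounded. Thus $|h^A_{\beta,q}|\leq C_6\sup_{\mathbb B}|A|$ on the circle $|t|=t_1$, and the Cauchy estimates apply.
\end{proof}

\subsection{The stationary phase expansion}
For small positive $t$, the cycles $\gamma(t)$ sweep out a thimble. The asymptotic expansion of the integral of $e^{-f/\hbar}A\,da^1\cdots da^d$ over this thimble is the termwise Laplace transform of the series for $P_A$. Accordingly, the \emph{stationary phase expansion} of the connection along $\gamma$ is the formal series
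\[
Z_\gamma=\sum_{s,m\geq0}\ \sum_{\beta,q}\hbar^s\,h^{A_s}_{\beta,q,m}\int_0^\infty e^{-t/\hbar}\,t^{\beta+m-1}(\log t)^q\,dt .
\]

\begin{thm}\label{thm:degenerate}
We have $Z_\gamma=\sum_{\beta\in\Sigma}\sum_{j=0}^{d-1}\hbar^\beta(\log\hbar)^jZ_{\beta,j}(\hbar)$, where each $Z_{\beta,j}$ is a Gevrey-1 power series.
\end{thm}

\begin{proof}
Substituting $t=\hbar x$ gives
\[
\int_0^\infty e^{-t/\hbar}t^{\beta+m-1}(\log t)^q\,dt
=\hbar^{\beta+m}\sum_{j=0}^q\binom qj(\log\hbar)^j\int_0^\infty e^{-x}x^{\beta+m-1}(\log x)^{q-j}dx .
\]
Fix $0<\epsilon'<\min\Sigma$. We have $|\log x|^{q-j}\leq c\,(x^{-\epsilon'}+x^{\epsilon'})$ for some $c$. The last integral is therefore at most $c'(m+1)!$ in modulus, with $c'$ independent of $m$. By Lemmas \ref{lem:amplitude} and \ref{lem:periods}, the coefficient of $\hbar^n$ in $Z_{\beta,j}$ is bounded by a constant times
\[
\sum_{s+m=n}C_5^{s+1}\,s!\;t_1^{-m}\,(m+1)! .
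\]
There are $n+1$ terms, and $s!\,(m+1)!\leq(n+1)!$. The sum is thus at most $C^{n+1}n!$ for a suitable $C$.
\end{proof}

\appendix

\section{Example computation: Wheels on the circle}\label{app:circle}

We check on a standard example that the exponential rate in Theorem \ref{thm:bound} is attained, and that the functions $W_\ell$ need not be entire. The example is one-dimensional Chern--Simons theory, cf.\ \cite{AM}.

Let $M=\R/\Z$. Then $\FM_M(2)$ is the annulus with coordinates $x\in\R/\Z$ and $s=y-x\in[0,1]$. The propagator is the smooth function
\[
\phi=\frac12-s,\qquad\text{with Fourier series}\qquad\sum_{n\neq0}\frac{e^{2\pi ins}}{2\pi in}.
\]
Let $k\geq4$ be even. Let $\Gamma$ be the cycle with $k$ vertices, each carrying one leg decorated by $dx$. Its integral is the trace of the $k$-th power of the operator with kernel $\phi$, namely
\[
\int_{M^k}\prod_{j\in\Z/k}\phi(x_j,x_{j+1})\,dx_1\cdots dx_k
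=\sum_{n\neq0}\frac1{(2\pi in)^k}=\pm\frac{2\zeta(k)}{(2\pi)^k}.
\]
So the integrals do not decay faster than exponentially.

Now take coefficients in a quadratic Lie algebra, placed in odd degree, and the zero mode $a=X\,dx$. A trivalent graph of loop order one that is not a wheel has a vertex with two legs. Its integrand vanishes, since $dx\wedge dx=0$. The wheel has $2k$ automorphisms, and hence
\[
W_{1,k}(X\,dx)=\pm\frac{\zeta(k)}{k\,(2\pi)^k}\,\tr(\ad_X^k).
\]
For $X\in\mathfrak{sl}_2$, the operator $\ad_X$ has eigenvalues $0,\pm\lambda$, and the trace equals $2\lambda^k$. The series $W_1$ therefore diverges as soon as $|\lambda|>2\pi$.

\end{document}
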